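\documentclass[12pt,oneside,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumerate}
\usepackage[margin=1.05in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\bP}{\mathbb P}
\newcommand{\sL}{\mathscr L}
\newcommand{\dif}{\,\mathrm d}
\newcommand{\e}{\mathrm e}
\newcommand{\eps}{\varepsilon}
\newcommand{\1}{\mathbf 1}
\allowdisplaybreaks

\begin{document}

\title[Stable-like operators with rough coefficients]{Heat kernels of
non-symmetric stable-like operators with rough coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $d\ge1$, $\alpha\in(0,2)$, and let $\sL$ be the non-symmetric operator on
$\R^d$ with jump kernel $\kappa(x,z)|z|^{-d-\alpha}$, where $\kappa$ lies between
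two positive constants. With no regularity assumption on $\kappa$, we show that
every strong Markov solution of the martingale problem has an essentially unique
invariant measure $m$, and a continuous heat kernel with respect to $m$ such that
$$
p(t,x,y)\asymp\frac{(1+t^{-1/\alpha}|x-y|)^{-d-\alpha}}{m(B(y,t^{1/\alpha}))}
\qquad\text{for all }t>0 .
$$
We obtain H\"older and time derivative estimates, and analyticity of the
semigroup in $L^p(m)$. We then find the thresholds for the modulus of continuity
$\omega$ of $x\mapsto\kappa(x,z)$. The classical stable-like bounds are
guaranteed if and only if $\omega$ is Dini. A density with respect to Lebesgue
measure is guaranteed if and only if $\omega$ is square Dini. The martingale
problem is well posed if $\omega(r)=o(|\log r|^{-1/2})$, and uniqueness can fail
if $\omega(r)=O(|\log r|^{-1/2})$.
\end{abstract}

\maketitle

\section{Introduction}

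For uniformly elliptic second order operators in divergence form, Aronson's
Gaussian bounds require no regularity of the coefficients. For an operator
$\sum a_{ij}(x)\partial_i\partial_j$ in non-divergence form they hold when the
coefficients are Dini continuous, but not in general; see \cite{DKL,KLS}. What
remains true without regularity is a theorem of Escauriaza \cite{Es}, which
builds on work of Bauman \cite{Ba}: the fundamental solution obeys Gaussian
bounds up to a factor determined by one positive solution of the adjoint
equation. In addition, the martingale problem is well posed for continuous
coefficients \cite{SV}, and the Aleksandrov--Bakelman--Pucci (ABP) estimate makes
the Green measure absolutely continuous.

The non-local counterpart of Aronson's theorem is due to Chen and Kumagai
\cite{CK}. Here we study the non-local counterpart of the non-divergence
operator. For $d\ge1$ and $\alpha\in(0,2)$, let
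\begin{equation}\label{L}
\sL f(x):=\int_{\R^d}\big(f(x+z)-f(x)-z^{(\alpha)}\cdot\nabla f(x)\big)
\frac{\kappa(x,z)}{|z|^{d+\alpha}}\dif z ,
\end{equation}
where $z^{(\alpha)}:=z\1_{\alpha>1}+z\1_{\alpha=1,\,|z|\le1}$. Our standing
assumption is that $\kappa$ is a Borel function with
\begin{equation}\tag{H}\label{H}
0<\kappa_0\le\kappa(x,z)\le\kappa_1,\qquad
\1_{\alpha=1}\int_{r<|z|<R}\frac{z\,\kappa(x,z)}{|z|^{d+1}}\dif z=0
\quad(0<r<R).
\end{equation}
The second condition is automatic when $\kappa$ is even in $z$. Write
$$
\rho_t(x):=t\,(t^{1/\alpha}+|x|)^{-d-\alpha},\qquad \rho:=\rho_1 .
$$
For $\kappa$ even in $z$ and H\"older continuous in $x$, Chen and Zhang
\cite[Theorem 1.1]{CZ16} proved that $\sL$ has a unique heat kernel $p^\kappa$
with respect to Lebesgue measure, and that
\begin{equation}\label{class}
C^{-1}\rho_t(x-y)\le p^\kappa(t,x,y)\le C\rho_t(x-y),\qquad t\in(0,1].
\end{equation}
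They also proved regularity estimates for $p^\kappa$ and analyticity of the
semigroup. Our aim is to find what is true when the H\"older condition is
removed, and how much continuity each of the classical conclusions needs.

A c\`adl\`ag process $X$ \emph{solves the martingale problem} if
$f(X_t)-\int_0^t\sL f(X_s)\dif s$ is a martingale for every $f\in C_b^2(\R^d)$.
A \emph{Markov solution} is a conservative strong Markov process
$\{X,\bP_x,x\in\R^d\}$ that solves the martingale problem under each $\bP_x$.
Its transition function is denoted by $P_t(x,\mathrm dy)$. Our main result is the
following.

\begin{theorem}\label{main}
Assume \eqref{H} and let $X$ be a Markov solution. Then $X$ has a nonzero
invariant Radon measure $m$, unique up to a constant factor, and
$P_t(x,\mathrm dy)=p(t,x,y)\,m(\mathrm dy)$ for a continuous function $p$ on
$(0,\infty)\times\R^d\times\R^d$. Put $V(y,r):=m(B(y,r))$. There are $C\ge1$ and
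$\eps,\gamma\in(0,1)$, depending only on $(d,\alpha,\kappa_0,\kappa_1)$, for
which the following hold for all $t>0$ and $x,y\in\R^d$.
\begin{enumerate}[\rm(i)]
\item (Doubling) $0<V(y,R)\le C(R/r)^{d+\alpha-\eps}V(y,r)$ for $0<r\le R$.
\item (Two-sided estimate) $C^{-1}q_t(x,y)\le p(t,x,y)\le Cq_t(x,y)$, where
$$
q_t(x,y):=\frac1{V(y,t^{1/\alpha})}
\Big(1+\frac{|x-y|}{t^{1/\alpha}}\Big)^{-d-\alpha}.
$$
\item (H\"older estimate) If $t\le t'\le2t$ and $|x-x'|+|y-y'|\le t^{1/\alpha}$,
then
$$
|p(t',x',y')-p(t,x,y)|\le C\Big(\frac{|t-t'|^{1/\alpha}+|x-x'|+|y-y'|}
{t^{1/\alpha}}\Big)^{\gamma}p(t,x,y).
$$
\item (Time derivative) $p$ is $C^1$ in $t$, and
$|\partial_tp(t,x,y)|\le Ct^{-1}p(t,x,y)$.
\item (Analyticity) $(P_t)$ is a bounded analytic $C_0$-semigroup on
$C_0(\R^d)$, and on $L^p(m)$ for every $p\in[1,\infty)$.
\end{enumerate}
Moreover, a Markov solution exists whenever $x\mapsto\kappa(x,z)$ is continuous
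for each $z$.
\end{theorem}

By a \emph{modulus} we mean a bounded, concave, nondecreasing function $\omega$
on $[0,\infty)$ with $\omega(0)=\omega(0+)=0$. We say that $\kappa$ has modulus
$\omega$ if $|\kappa(x,z)-\kappa(y,z)|\le\omega(|x-y|)$ for all $x,y,z$.

\begin{theorem}\label{pos}
Assume \eqref{H}, and let $\kappa$ have modulus $\omega$.
\begin{enumerate}[\rm(a)]
\item There is $\delta_0=\delta_0(d,\alpha,\kappa_0,\kappa_1)>0$ such that the
martingale problem has a unique solution for every initial law whenever
$\limsup_{r\to0}\omega(r)|\log r|^{1/2}\le\delta_0$.
\item If $\int_0^1\omega(r)^2r^{-1}\dif r<\infty$, then {\rm(a)} applies, and $m$
and all $P_t(x,\cdot)$, $t>0$, are absolutely continuous.
\item If $\int_0^1\omega(r)r^{-1}\dif r<\infty$, then $P_t(x,\cdot)$ has a jointly
continuous Lebesgue density $p^\kappa$. It satisfies \eqref{class} and
$|\partial_tp^\kappa|\le Ct^{-1}p^\kappa$, with
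$C=C(d,\alpha,\kappa_0,\kappa_1,\omega)$. The semigroup is analytic on
$L^p(\R^d)$ for every $p\in[1,\infty)$.
\end{enumerate}
\end{theorem}

All three conditions are sharp, in every dimension and for every $\alpha$.

\begin{theorem}\label{neg}
Let $0<\kappa_0<\kappa_1$. In each item below, $\kappa$ is even in $z$ and
satisfies \eqref{H}.
\begin{enumerate}[\rm(a)]
\item There is a continuous $\kappa$ with
$|\kappa(x,z)-\kappa(y,z)|\le C(\log(\e+|x-y|^{-1}))^{-1/2}$ that has two Markov
solutions. One satisfies \eqref{class} for all $t>0$. For the other, every
$P_t(x,\cdot)$ is singular with respect to Lebesgue measure.
\item For every modulus with $\int_0^1\omega(r)^2r^{-1}\dif r=\infty$ there is a
$\kappa$ with modulus $\omega$ such that, for every Markov solution, every
$P_t(x,\cdot)$ is singular.
\item For every modulus with $\int_0^1\omega(r)r^{-1}\dif r=\infty$ there is a
$\kappa$ with modulus $\omega$ such that, for every Markov solution and all
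$t>0$, $x\in\R^d$,
$$
\limsup_{r\to0}r^{-d}P_t(x,B(0,r))=\infty,\qquad
\liminf_{r\to0}r^{-d}P_t(x,B(\pi e_1,r))=0 .
$$
So both inequalities in \eqref{class} fail.
\item There is a Borel $\kappa$ for which the martingale problem has no solution,
whatever the initial law.
\end{enumerate}
\end{theorem}

\begin{remark}\rm
Parts (a), (b) and (d) of Theorem \ref{neg} explain the form of Theorem
\ref{main}. Without regularity, uniqueness, absolute continuity and even
existence can fail, but the estimates hold for every Markov solution. The
estimates are global in time, whereas the constants in \cite{CZ16} depend on the
time horizon. We consider only time-independent $\kappa$. We do not look for the
best exponent $\gamma$, for gradient estimates, or for the best value of
$\delta_0$.
\end{remark}

The theorem of \cite{CZ16} has been extended to kernels that are time-dependent
and not even in $z$ \cite{CZ18}, and to more general L\'evy kernels
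\cite{KSV,GS}, under H\"older continuity in $x$. The weakest modulus for which we
know \eqref{class} to have been proved is that of \cite{CZ20}, namely
$\omega=\ell^2$ with $\ell$ a slowly varying Dini function. For
$\omega(r)=|\log r|^{-\theta}$ this means $\theta>2$. By the theorems above the
exact range is $\theta>1$. Uniqueness for the martingale problem was obtained by
Bass and Tang \cite{BT} under a continuity condition, and by Jin \cite{Jin} under
Dini continuity; see also \cite{CKP}. We know of no earlier example of
non-uniqueness for \eqref{L}. Theorem \ref{neg}(a) shows that the
Stroock--Varadhan theorem has no analogue for this class.

Two recent papers are close to parts (b) of Theorems \ref{pos} and \ref{neg}.
Dong, Jung and Kim \cite{DJK} prove $L^p$ estimates for $\sL$ under the square
Dini condition. Adapting a construction of C.~Liu, they show that this condition
is sharp for those estimates. Thus the square Dini threshold first appeared in
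their work, and Theorem \ref{pos}(b) is a probabilistic relative of their result.
Jiang and Xu \cite{JX} disprove the $L^p$ ABP estimate for \eqref{L} by making
periodic adjoint solutions concentrate. Their coefficient oscillates with a fixed
amplitude at arbitrarily small scales. Theorem \ref{neg}(b) gives a singular
Green measure for every modulus that is not square Dini.

We now describe the approach. Levi's method is not available for rough $\kappa$.
We show instead that $P_1f(x)$ is comparable to a weighted space-time average of
$P_sf$. This is a Harnack inequality without time lag, proved with the L\'evy
system in the tradition of Bass and Levin \cite{BL}. For symmetric kernels,
Harnack inequalities without time lag were found by Liao and Weidner \cite{LW}.
It leads to a factorization of $P_t(x,\mathrm dy)$, from which $m$ is
constructed. The idea of normalizing by an adjoint solution comes from
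\cite{Ba,Es}. The H\"older estimate is a version of the usual oscillation
argument, and the time derivative is reached by iterating difference quotients
as in \cite[Chapter 5]{CC}. For Theorem \ref{pos} we freeze the coefficient in
the adjoint equation; parts (a) and (b) use a Littlewood--Paley decomposition, as
does \cite{DJK}. The examples have lacunary symbols of the kind introduced by
Ching \cite{Ch}, arranged so that the invariant measure is exactly a Riesz
product.

As in \cite{CZ16}, there is an application to the equation
$\mathrm dX_t=A(X_{t-})\,\mathrm dY_t$, where $Y$ is a rotationally symmetric
$\alpha$-stable process. Let $A$ be a continuous matrix function with $A$ and
$A^{-1}$ bounded. By \cite[Theorem 7.1]{BC} the weak solution is unique.

\begin{corollary}\label{sde}
The conclusions of Theorem \ref{main} hold for the solution of this equation. If
$A$ has a modulus $\omega$ with $\int_0^1\omega(r)r^{-1}\dif r<\infty$, then the
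solution has a continuous transition density satisfying \eqref{class}.
\end{corollary}

Section 2 collects preliminaries. In Section 3 we construct $m$ and prove the
two-sided estimate. Sections 4, 5 and 6 contain the proofs of Theorems
\ref{main}, \ref{pos} and \ref{neg}, respectively.

We write $f\preceq g$ for $f\le Cg$, and $f\asymp g$ if also $g\preceq f$. The
same symbols are used for measures and kernels. Unless otherwise indicated,
constants depend only on $(d,\alpha,\kappa_0,\kappa_1)$. The \emph{spectrum} of a
tempered distribution is the support of its Fourier transform.

\section{Preliminaries}

\subsection{Scaling and a barrier}
If $X$ solves the martingale problem for $\kappa$, then $r^{-1}X_{r^\alpha t}$
solves it for $\kappa(rx,rz)$, which again satisfies \eqref{H}. We often use this
to reduce to $t=1$. We also use the elementary inequalities
\begin{equation}\label{rho}
\rho(x)\rho(y)\le\rho(x+y),\qquad \rho_s*\rho_t\asymp\rho_{s+t},\qquad
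\rho_t\le(t/s)\rho_s\quad(s\le t).
\end{equation}

\begin{lemma}\label{bar}
Let $b(z)$ be a bounded Borel function satisfying the second condition in
\eqref{H}, and let $\sL^b$ be the operator \eqref{L} with $b$ in place of
$\kappa$. If $|\nabla^j\psi|\le r^{-j}\rho_{r^\alpha}(\cdot-a)$ for $j=0,1,2$,
then $|\sL^b\psi|\preceq\|b\|_\infty r^{-\alpha}\rho_{r^\alpha}(\cdot-a)$. In
particular $|\sL\psi|\preceq r^{-\alpha}\rho_{r^\alpha}(\cdot-a)$.
\end{lemma}

\begin{proof}
We may take $r=1$ and $a=0$. By Taylor's formula, the integral over $|z|\le1$ is
$\preceq\|b\|_\infty\rho(x)$. For $|z|>1$, the difference in \eqref{L} is at most
$\rho(x+z)+\rho(x)(1+|z|\1_{\alpha>1})$, and it remains to use
$\rho*\rho\preceq\rho$. For the last assertion take $b=\kappa(x,\cdot)$ at the
point $x$.
\end{proof}

\subsection{L\'evy system and exit times}
Put $J(x,y):=\kappa(x,y-x)|y-x|^{-d-\alpha}$. For every solution of the
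martingale problem and every nonnegative predictable $F_s(y)$,
\begin{equation}\label{LS}
\E\sum_{s:\,X_s\ne X_{s-}}F_s(X_s)
=\E\int_0^\infty\!\!\int_{\R^d}F_s(y)J(X_s,y)\dif y\dif s ;
\end{equation}
see \cite[Theorem II.2.42]{JS}. Let $\tau_{x,r}:=\inf\{t:|X_t-x|>r\}$.

\begin{lemma}\label{exit}
Let $X$ be a Markov solution.
\begin{enumerate}[\rm(i)]
\item $\bP_x(\tau_{x,r}\le t)\preceq tr^{-\alpha}$. Hence
$\E_x[\tau_{x,r}\wedge r^\alpha]\asymp r^\alpha$.
\item $\E_x\rho(X_T-a)\asymp\rho(x-a)$ for every stopping time $T\le1$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), apply optional stopping to $f((\cdot-x)/r)$, where $f\ge0$ is smooth,
$f(0)=0$ and $f=1$ off $B(0,1)$. For (ii), let
$\psi(y)=(1+|y-a|^2)^{-(d+\alpha)/2}$. By Lemma \ref{bar},
$|\sL\psi|\le C\psi$. So $\e^{-Cs}\psi(X_s)$ is a supermartingale and
$\e^{Cs}\psi(X_s)$ is a submartingale.
\end{proof}

\subsection{Frozen operators}
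Let $\sL_y:=\sL^{\kappa(y,\cdot)}$. It generates a L\'evy process, with semigroup
$P^y_t$ and smooth density $p^y_t$. By \cite[Theorem 2.2]{CZ20} and scaling,
\begin{equation}\label{levy}
p^y_t\asymp\rho_t,\qquad|\nabla^jp^y_t|\le C_jt^{-j/\alpha}\rho_t
\qquad(t>0,\ j\ge1).
\end{equation}
If $\kappa$ is continuous in its first variable, Fourier inversion shows that
$p^y_t$ and its derivatives depend continuously on $y$.

\section{Invariant measure and two-sided estimates}

In this section $X$ is a Markov solution, and only \eqref{H} is assumed.

\subsection{A mean value estimate}
For a bounded Borel function $f\ge0$, put
$$
u(s,z):=P_sf(z),\qquad
A(x):=\int_0^1\!\!\int_{\R^d}u(s,z)\rho(z-x)\dif z\dif s .
$$

\begin{lemma}\label{mv}
We have $u(1,x)\asymp A(x)$. If $f=0$ on $B(x,1)$, then also
$u(s,x)\preceq A(x)$ for all $s\in[0,1]$.
\end{lemma}

\begin{proof}
We may take $x=0$.

(Step 1). We prove the lower bound. Fix $c\in(0,\kappa_0]$ with
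$c\|\rho\|_1\le\frac14$. At a jump time $s$ let
$$
\pi_s:=c\,\rho(X_s-X_{s-})/J(X_{s-},X_s)\in[0,1],
$$
and let $\pi_s:=0$ at other times. Put $Z_s:=\prod_{v\le s}(1-\pi_v)$. By
\eqref{LS}, $\E_0\sum_{s\le1}\pi_s\le\frac14$. Choose $K$ with
$\bP_0(\tau_{0,K}\le1)\le\frac14$. Then $\E_0[Z_s;|X_s|\le K]\ge\frac12$ for
$s\le1$. Since $\sum_{s\le1}Z_{s-}\pi_s=1-Z_1\le1$, the strong Markov property at
the jump times and \eqref{LS} give
\begin{align*}
u(1,0)&\ge\E_0\Big[f(X_1)\sum_{s\le1}Z_{s-}\pi_s\Big]
=\E_0\sum_{s\le1}Z_{s-}\pi_s\,u(1-s,X_s)\\
&=c\int_0^1\E_0\Big[Z_s\int_{\R^d}\rho(z-X_s)u(1-s,z)\dif z\Big]\dif s
\succeq A(0).
\end{align*}

(Step 2). We prove the two upper bounds together. Set $u(s,\cdot):=0$ for $s<0$.
For the first bound, let $\delta(s,z):=(1-|z|)\wedge s^{1/\alpha}$ on
$D:=(0,1]\times B(0,1)$. For the second, let $\delta(s,z):=1-|z|$ on
$D:=(-\infty,1]\times B(0,1)$. In both cases it suffices to show that the finite
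number $M:=\sup_D\delta^{d+\alpha}u$ is $\preceq A(0)$.

Fix $(s,z)\in D$ with $s>0$ and $\theta\in(0,\frac14)$. Put
$r:=\theta\delta(s,z)$ and $\sigma:=\tau_{z,r}\wedge r^\alpha$. Then
$$
u(s,z)=\E_z\,u(s-\sigma,X_\sigma).
$$
Indeed, the event $\sigma>s$ can occur only in the second case, and on it
$f(X_s)=0$. Let $G:=\{|X_\sigma-z|\ge2r\}$. By \eqref{LS} and Lemma
\ref{exit}(i),
$$
\bP_z(G)\asymp r^{-\alpha}\E_z\sigma\ge c_0,
$$
so $\bP_z(G)\ge c_1$ for some $c_1>0$ independent of $\theta$. If $|w-z|\le r$
and $|y-z|\ge2r$, then $J(w,y)\preceq r^{-d-\alpha}\rho(y)$. Hence \eqref{LS}
gives
$$
\E_z[u(s-\sigma,X_\sigma);G]\preceq r^{-d-\alpha}A(0).
$$
Off $G$ we have $\delta(s-\sigma,X_\sigma)\ge\lambda_\theta\delta(s,z)$, where
$\lambda_\theta:=(1-2\theta)\wedge(1-\theta^\alpha)^{1/\alpha}$. Therefore
$$
M\le(1-c_1)\lambda_\theta^{-d-\alpha}M+C\theta^{-d-\alpha}A(0).
$$
Since $\lambda_\theta\to1$ as $\theta\to0$, a small $\theta$ gives
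$M\preceq A(0)$.
\end{proof}

\subsection{Factorization of the transition function}
Define $\mu_t:=\int_{\R^d}P_t(x,\cdot)\dif x$.

\begin{lemma}\label{fact}
For all $t>0$ and $x\in\R^d$:
\begin{enumerate}[\rm(i)]
\item $P_s(x,\cdot)\asymp P_t(x,\cdot)$ for $t\le s\le2t$;
\item $P_t(x,\mathrm dy)\asymp\rho_t(x-y)\,\mu_t(\mathrm dy)$;
\item $\mu_t(B(x,t^{1/\alpha}))\asymp t^{d/\alpha}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take $t=1$.

(i) The function $A$ is a superposition of translates of $\rho$. By Lemmas
\ref{mv} and \ref{exit}(ii),
$$
u(s,\cdot)=P_{s-1}u(1,\cdot)\asymp P_{s-1}A\asymp A\asymp u(1,\cdot).
$$

(ii) Suppose first that $f$ vanishes off $B(0,1)$. We claim that
\begin{equation}\label{off}
u(1,x)\asymp\rho(x)A(0).
\end{equation}
By \eqref{rho}, $\rho(x)A(0)\le A(x)\le A(0)/\rho(x)$. This gives the lower
bound, and the upper bound for $|x|\le3$. For $|x|>3$ let
$T:=\inf\{s:|X_s|<3\}$, so that
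$$
u(1,x)=\E_x[u(1-T,X_T);T\le1].
$$
If $2\le|X_T|\le3$, the second part of Lemma \ref{mv} gives
$u(1-T,X_T)\preceq A(X_T)\preceq A(0)$. Also $\bP_x(T\le1)\preceq\rho(x)$ by
Lemma \ref{exit}(ii). Next, $J(w,y)\preceq\rho(w)$ for $|w|\ge3$ and $|y|<2$. So
by \eqref{LS} the event $|X_T|<2$ contributes at most
$$
C\int_0^1\E_x\rho(X_s)\int_{|y|<2}u(1-s,y)\dif y\dif s\preceq\rho(x)A(0).
$$
This proves \eqref{off}. Integrating in $x$ gives $\mu_1(f)\asymp A(0)$, and so
$u(1,x)\asymp\int\rho(x-y)f(y)\mu_1(\mathrm dy)$. The same holds for any unit
ball in place of $B(0,1)$. A general $f\ge0$ is a sum of such functions.

(iii) By (ii), $\mu_1(B(x,1))\asymp P_1(x,B(x,1))\le1$. By Lemma \ref{exit}(i)
there is a constant $s\in(0,1)$ with $P_s(x,B(x,1))\ge\frac12$. Now apply (i)
finitely many times.
\end{proof}

\subsection{Construction of the invariant measure}

\begin{lemma}\label{quasi}
Let $T\in(0,\infty]$, and let $\nu$ be a nonzero Radon measure with
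$\nu P_t\asymp\nu$ for $t\le T$. Then, for $t=r^\alpha\le T$,
\begin{equation}\label{nu}
\nu(\mathrm dy)\asymp(\rho_t*\nu)(y)\,\mu_t(\mathrm dy),\qquad
(\rho_t*\nu)(y)\asymp r^{-d}\nu(B(y,r)).
\end{equation}
Moreover, $F_y(r):=\int(r+|x-y|)^{-d-\alpha}\nu(\mathrm dx)$ satisfies
\begin{equation}\label{decay}
F_y(R)\le(r/R)^\eps F_y(r),\qquad0<r\le R\le T^{1/\alpha},
\end{equation}
for a constant $\eps\in(0,1)$.
\end{lemma}

\begin{proof}
The first relation follows by integrating Lemma \ref{fact}(ii) against $\nu$. By
\eqref{rho}, $\rho_t*\nu$ is comparable on $B(y,r)$ to its value at $y$. So Lemma
\ref{fact}(iii) gives the second relation, and in particular $\rho_t*\nu$ is
finite. Finally $F_y(r)=r^{-\alpha}(\rho_t*\nu)(y)$, and
$$
-rF_y'(r)=(d+\alpha)\,r\int\frac{\nu(\mathrm dx)}{(r+|x-y|)^{d+\alpha+1}}
\succeq r^{-d-\alpha}\nu(B(y,r))\asymp F_y(r).
$$
Integration gives \eqref{decay}.
\end{proof}

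\begin{theorem}\label{inv}
There is a nonzero invariant Radon measure $m$, unique up to a constant factor.
It satisfies Theorem \ref{main}{\rm(i)}, and
\begin{equation}\label{two}
P_t(x,\mathrm dy)\asymp q_t(x,y)\,m(\mathrm dy).
\end{equation}
Moreover $\int\rho\dif m<\infty$, and
\begin{equation}\label{adj}
\int\sL\varphi\dif m=0\qquad\text{if }|\nabla^j\varphi|\le C_\varphi\,\rho
\text{ for }j=0,1,2 .
\end{equation}
\end{theorem}

\begin{proof}
(Step 1). For $T\ge1$ let $\nu_T:=c_T\int_T^{2T}P_s(0,\cdot)\dif s$, where $c_T$
is chosen so that $\nu_T(\rho)=1$. By Lemma \ref{fact}(i), for $t\le T$,
\begin{equation}\label{almost}
\nu_TP_t\asymp\nu_T,\qquad|\nu_TP_t-\nu_T|\preceq(t/T)\,\nu_T .
\end{equation}
By \eqref{nu} and \eqref{rho}, $\nu_T\preceq\rho^{-1}\mu_1$. So the densities
$\mathrm d\nu_T/\mathrm d\mu_1$ are locally bounded, uniformly in $T$. By weak*
compactness there are $T_j\to\infty$ and a Radon measure $m$ such that
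$\nu_{T_j}(g)\to m(g)$ for every bounded Borel $g$ with compact support. By
\eqref{decay},
$$
\int_{|x|>R}\rho\dif\nu_T\preceq R^{-\eps}\qquad(1\le R\le T^{1/\alpha}).
$$
Hence the convergence extends to all Borel $g$ with $|g|\le C\rho$. In particular
$m(\rho)=1$. If $g$ is bounded with compact support, then
$|P_tg|\le C_{t,g}\,\rho$ by Lemma \ref{fact}. So \eqref{almost} yields
$m(P_tg)=m(g)$.

(Step 2). Apply Lemma \ref{quasi} to $m$ with $T=\infty$. Relation \eqref{nu}
gives
$$
\mu_t(\mathrm dy)\asymp t^{d/\alpha}\,V(y,t^{1/\alpha})^{-1}\,m(\mathrm dy),
$$
and \eqref{two} follows from Lemma \ref{fact}(ii). Since
$V(y,r)\asymp r^{d+\alpha}F_y(r)$, \eqref{decay} gives the doubling estimate. For
\eqref{adj}, note that $|\sL\varphi|\le C\rho$ by Lemma \ref{bar}, and integrate
the identity $P_1\varphi-\varphi=\int_0^1P_s\sL\varphi\dif s$ against $m$.

(Step 3). Let $m'$ be another nonzero invariant Radon measure. By \eqref{nu},
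$$
h:=\frac{\mathrm dm'}{\mathrm dm}\asymp\frac{\rho_t*m'}{\rho_t*m}
\qquad\text{for every }t>0 .
$$
The right side is comparable to a constant on $B(0,t^{1/\alpha})$. Letting
$t\to\infty$, we get $\operatorname{ess\,sup}h\preceq c:=\operatorname{ess\,inf}h$,
and so $c>0$. The measure $m'-cm$ is invariant and nonnegative, and its density
has essential infimum zero. By what was just proved, it is the zero measure.
\end{proof}

\section{Proof of Theorem \ref{main}}

\subsection{H\"older estimate}
For bounded $g$, let $\widehat P_tg$ be the density of $(gm)P_t$ with respect to
$m$. This defines a positive semigroup on $L^\infty(m)$ with
$\widehat P_t1=1$. Let $(Q_t,k_t(x,y))$ denote either $(P_t,q_t(x,y))$ or
$(\widehat P_t,q_t(y,x))$. By \eqref{two},
$$
Q_tf(x)\asymp\int k_t(x,y)f(y)\,m(\mathrm dy),\qquad f\ge0 .
$$
In the second case this holds $m$-a.e., and suprema and infima in the space
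variable are understood as essential ones. The doubling estimate gives the
following properties in both cases.
\begin{enumerate}[(K1)]
\item $k_{t'}(x',y')\asymp k_t(x,y)$ if $t'/t\in[\frac14,4]$ and
$|x-x'|+|y-y'|\le2t^{1/\alpha}$. Since $Q_t1=1$, it follows that
$\int k_t(x,y)\,m(\mathrm dy)\asymp1$ for every $x$.
\item $k_{r^\alpha}(x,y)\preceq(r/R)^\eps k_{R^\alpha}(x,y)$ if
$r\le R\le|x-y|$.
\end{enumerate}

\begin{lemma}\label{osc}
Let $f\ge0$ be bounded, $u(s,\cdot):=Q_sf$, $x\in\R^d$ and
$A:=\int k_1(x,y)f(y)\,m(\mathrm dy)$. For $r\in(0,1]$, the oscillation of $u$ on
$\{|s-1|\le r^\alpha/2\}\times B(x,r)$ is $\preceq r^\gamma A$, where $\gamma>0$
is a constant.
\end{lemma}

\begin{proof}
Let $\theta^\alpha\le\frac12$, and let $D_j$ be the above cylinder with
$r=\theta^j$. Let $a_j$ and $b_j$ be the infimum and supremum of $u$ on $D_j$,
and put $o_j:=b_j-a_j$. By (K1), $b_0\preceq A$. Below, the constants $c$ and $C$
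do not depend on $\theta$.

Fix $j\ge0$, and put $h:=\theta^{(j+1)\alpha}$ and $v:=u(1-h,\cdot)$. Write
$v=v_0+v_1$ with $v_0:=(v\vee a_j)\wedge b_j$. For $(s,w)\in D_{j+1}$ we have
$u(s,w)=Q_{s'}v(w)$, where $s':=s-1+h\in[h/2,3h/2]$. Also
$k_{s'}(w,\cdot)\asymp k_h(x,\cdot)$. Hence
$$
Q_{s'}v_0(w)-a_j\succeq\int k_h(x,\cdot)(v_0-a_j)\dif m,\qquad
b_j-Q_{s'}v_0(w)\succeq\int k_h(x,\cdot)(b_j-v_0)\dif m .
$$
The right sides do not depend on $(s,w)$, and their sum is $\succeq o_j$. So the
oscillation of $Q_{s'}v_0(w)$ over $D_{j+1}$ is at most $(1-c)o_j$.

Next, $v_1=0$ on $B(x,\theta^j)$, $|v_1|\le o_i$ on $B(x,\theta^i)$ for $i<j$,
and $|v_1|\le v+CA$ everywhere. By (K1) and the semigroup property,
$\int k_1(x,\cdot)\,v\dif m\preceq A$. Applying (K2) on each annulus and off
$B(x,1)$, we obtain
$$
o_{j+1}\le(1-c)o_j+C\sum_{i<j}\theta^{(j-i)\eps}o_i+C\theta^{(j+1)\eps}A .
$$
Choose $\theta$ so that $C\sum_{i\ge1}\theta^{i\eps/2}+C\theta^\eps\le c/2$. Then
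choose $\gamma\in(0,\eps/2]$ with $\theta^\gamma\ge1-c/2$. By induction,
$o_j\le(A\vee o_0)\theta^{j\gamma}$.
\end{proof}

Fix $(t,x)$, and let $g$ be the density of $P_{t/2}(x,\cdot)$ with respect to
$m$. It is bounded, by \eqref{two} and doubling. The density of $P_t(x,\cdot)$ is
$\widehat P_{t/2}g$. By Lemma \ref{osc} for $\widehat P$ and scaling, it has a
continuous version $p(t,x,\cdot)$, which satisfies (iii) in the variable $y$.
Since $m$ has full support, \eqref{two} and (K1) give (ii) at every point.

Lemma \ref{osc} for $P$ holds for every bounded $f\ge0$. Together with (K1), it
therefore gives the inequality of measures
\begin{equation}\label{tv}
|P_{t'}(x',\cdot)-P_t(x,\cdot)|\preceq
\Big(\frac{|t-t'|^{1/\alpha}+|x-x'|}{t^{1/\alpha}}\Big)^\gamma P_t(x,\cdot)
\end{equation}
in the range of (iii). The densities are continuous, so the same inequality holds
pointwise for $p$. This proves (iii), and with it the joint continuity of $p$.

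\subsection{Time derivative and analyticity}
Put $D_h:=P_h-I$. Call $\beta\in(0,1]$ \emph{admissible} if
$|D_hP_t|\preceq(h/t)^\beta P_t$ as kernels, for $0<h\le t$. By \eqref{tv}, all
small $\beta$ are admissible. If $\beta$ is admissible, then
\begin{equation}\label{second}
|D_h^2P_t|=|(D_hP_{t/2})^2|\preceq(h/t)^{2\beta}P_t,\qquad h\le t/2 .
\end{equation}
Given $h\le t$, choose $N\ge0$ with $t/2<2^Nh\le t$. Iterating the identity
$2D_h=D_{2h}-D_h^2$ gives
$$
D_hP_t=2^{-N}D_{2^Nh}P_t-\sum_{i<N}2^{-i-1}D_{2^ih}^2P_t .
$$
By \eqref{second}, $(2\beta)\wedge1$ is admissible, provided $2\beta\ne1$. If we
start from a $\beta$ that is not a power of $2$, finitely many steps show that
$1$ is admissible.

Thus the first and second differences of $t\mapsto p(t,x,y)$ are bounded by
$C(h/t)p$ and $C(h/t)^2p$. So this function is locally $C^{1,1}$, with
$|\partial_tp|\preceq p/t$ and $|\partial_t^2p|\preceq p/t^2$ a.e. This proves
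(iv).

By (ii) and (iii), $P_t$ maps $C_0(\R^d)$ into itself. It is a contraction on
$L^p(m)$, because $m$ is invariant. Let $\|\cdot\|$ be the norm of one of these
spaces. For $f\in C_c^\infty$ we have $|\sL f|\le C_f\rho$ and
$\|P_tf-f\|\le t\|\sL f\|$, so the semigroup is strongly continuous. By the
bounds on $\partial_tp$ and $\partial_t^2p$, the map $t\mapsto P_t$ is
differentiable in operator norm, and $\|\partial_tP_t\|\preceq1/t$. Now (v)
follows from \cite[Theorem II.4.6]{EN}.

\subsection{Existence}

\begin{lemma}\label{cpt}
Let $\kappa^{(j)}$ and $\kappa$ satisfy \eqref{H} and be continuous in $x$.
Suppose that $\kappa^{(j)}(\cdot,z)\to\kappa(\cdot,z)$ locally uniformly for each
$z$, and let $P^{(j)}_t$ be the semigroup of a Markov solution for
$\kappa^{(j)}$. Then, along a subsequence, $P_t^{(j)}f\to P_tf$ uniformly for all
$t\ge0$ and $f\in C_0(\R^d)$, where $P_t$ is the semigroup of a Markov solution
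for $\kappa$.
\end{lemma}

\begin{proof}
Let $f\in C_c^\infty$. We have $|\sL^{(j)}f|\le C_f\rho$, and
$\sL^{(j)}f\to\sL f$ locally uniformly by dominated convergence. So the
convergence is uniform and $\sL f\in C_0$. The functions $P_t^{(j)}f(x)$ are
uniformly Lipschitz in $t$. By \eqref{tv} they are equicontinuous in $x$. By
Lemma \ref{exit}(ii) they are bounded by $C\rho(x)$ on bounded time intervals.
The Arzel\`a--Ascoli theorem and a diagonal argument give a subsequence that
converges, locally uniformly in $t$, to a Feller semigroup $P_t$. It satisfies
$P_tf-f=\int_0^tP_s\sL f\dif s$ for $f\in C_c^\infty$, and it is conservative by
Lemma \ref{exit}(i). By cutting off and mollifying, the identity extends to
$f\in C_b^2$. So the associated Feller process is a Markov solution.
\end{proof}

If $\kappa$ satisfies \eqref{H} and is H\"older continuous in $x$, uniformly in
$z$, then there is a Feller process solving the martingale problem. See
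\cite[Theorem 1.1]{CZ18}, or \cite{CZ16} when $\kappa$ is even in $z$. If
$\kappa$ is only continuous in $x$, mollify it in $x$ and apply Lemma \ref{cpt}.
The proof of Theorem \ref{main} is complete.\qed

\section{Proofs of Theorem \ref{pos} and Corollary \ref{sde}}

Throughout this section $\kappa$ has modulus $\omega$. By concavity, $\omega$ is
subadditive, and $\omega(\lambda r)\le(1+\lambda)\omega(r)$.

\subsection{An $L^2$ estimate for resolvent measures}
Fix a radial $\chi\in C_c^\infty(B(0,2))$ with $0\le\chi\le1$ and $\chi=1$ on
$B(0,1)$. Let $S_k:=\chi(2^{-k}D)$ be the corresponding Fourier multipliers. Put
$\Delta_0:=S_0$ and $\Delta_k:=S_k-S_{k-1}$ for $k\ge1$, and let $\Phi_k$ be the
convolution kernel of $\Delta_k$. Define
$$
\varrho_k:=\rho_{2^{-k\alpha}},\qquad
h_k(x):=\omega(2^{-k}+|x|)\varrho_k(x),\qquad\omega_k:=\|h_k\|_1 .
$$
A decomposition into dyadic annuli shows that
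\begin{equation}\label{omk}
\omega(2^{-k})\preceq\omega_k\preceq\sum_{i\ge0}2^{-i\alpha}\omega(2^{i-k}).
\end{equation}
Define also
$$
F_{k,y}:=\int_0^\infty\e^{-t}P^y_t[\Phi_k(\cdot-y)]\dif t,\qquad
K_k(x,y):=\big((\sL_x-\sL_y)F_{k,y}\big)(x),
$$
and $T_kf(y):=\int K_k(x,y)f(x)\dif x$.

\begin{lemma}\label{ker}
For $k\ge0$ and $0\le j\le3$,
\begin{equation}\label{FK}
|\nabla^jF_{k,y}(x)|\preceq2^{k(j-\alpha)}\varrho_k(x-y),\qquad
|K_k(x,y)|\preceq h_k(x-y).
\end{equation}
Hence $\|T_kf\|_2\preceq\omega_k\|f\|_2$. If $l\ge k$ and $f\in L^2$ has spectrum
in $\{|\xi|\ge2^l\}$, then
\begin{equation}\label{high}
\|T_kf\|_2\preceq(\omega_l+2^{k-l}\omega_k)\|f\|_2 .
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{levy} and \eqref{rho},
$$
|\nabla^jP^y_t\Phi_k|\preceq2^{kj}\rho_t*\varrho_k
\preceq2^{kj}(1+2^{k\alpha}t)\varrho_k .
$$
This suffices for $k=0$, and for the part $t\le2^{-k\alpha}$ of the integral. For
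$k\ge1$, $\Phi_k$ has spectrum in an annulus. So it is $2^{-4k}$ times the
bi-Laplacian of $2^{kd}\widetilde\Phi(2^k\cdot)$, for a fixed Schwartz function
$\widetilde\Phi$. Moving these four derivatives onto $p^y_t$, we get
$$
|\nabla^jP^y_t\Phi_k|\preceq2^{kj}(2^{k\alpha}t)^{1-4/\alpha}\varrho_k,
\qquad t>2^{-k\alpha}.
$$
Since $1-4/\alpha<-1$, integration in $t$ gives the first bound in \eqref{FK}.
The second follows from Lemma \ref{bar} with
$b=\kappa(x,\cdot)-\kappa(y,\cdot)$.

To prove \eqref{high}, let $\Psi$ be the kernel of $S_{l-1}$. Then $\Psi*f=0$ and
$\int\Psi=1$, so
$$
T_kf(y)=\iint\big(K_k(x,y)-K_k(x+v,y)\big)\Psi(v)f(x)\dif v\dif x .
$$
With $F=F_{k,y}$, we have
\begin{align*}
K_k(x+v,y)-K_k(x,y)={}&\big((\sL_{x+v}-\sL_x)F\big)(x+v)\\
&+\int_0^1\big((\sL_x-\sL_y)(v\cdot\nabla F)\big)(x+\theta v)\dif\theta .
\end{align*}
By Lemma \ref{bar}, this is at most a constant times
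$$
\omega(|v|)\varrho_k(x-y+v)
+2^k|v|\,\omega(|x-y|)\int_0^1\varrho_k(x-y+\theta v)\dif\theta .
$$
This is a function of $x-y$. By subadditivity of $\omega$, its $L^1$ norm is
$\preceq\omega(|v|)+2^k|v|(\omega_k+\omega(|v|))$. Now use
$\omega(|v|)\le(1+2^l|v|)\omega(2^{-l})$, integrate against $|\Psi(v)|$, and
apply Young's inequality.
\end{proof}

Let $X$ be any solution of the martingale problem whose initial law has a density
$g\in L^2$. Put $\mu:=\int_0^\infty\e^{-t}\,\bP(X_t\in\cdot)\dif t$. Then
$\int(F-\sL F)\dif\mu=\int Fg\dif x$ for $F\in C_b^2$. Since
$(1-\sL_y)F_{k,y}=\Phi_k(\cdot-y)$, this gives
\begin{equation}\label{res}
\Delta_k\mu(y)=\int F_{k,y}(x)g(x)\dif x+\int K_k(x,y)\,\mu(\mathrm dx).
\end{equation}

\begin{lemma}\label{apriori}
Let $E_k:=\sum_{j\le k}\|\Delta_j\mu\|_2^2$. For $k\ge1$,
$$
\|\Delta_k\mu\|_2\preceq2^{-k\alpha}\|g\|_2+\omega_kE_{k-1}^{1/2},\qquad
E_k\preceq(1+\|g\|_2^2)\exp\Big(C\sum_{j\le k}\omega_j^2\Big).
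$$
\end{lemma}

\begin{proof}
Fix a Schwartz function $\phi\ge0$ with integral one and spectrum in
$B(0,\frac12)$, and put $\phi_k:=2^{kd}\phi(2^k\cdot)$. We have
$h_k(x-v)\asymp h_k(x)$ for $|v|\le2^{-k}$. Also $\phi$ is real analytic, so it
has positive mass in $B(0,1)$. Hence $h_k\preceq h_k*\phi_k$. Since $\mu$ is
nonnegative and $\phi_k*\mu=\phi_k*S_{k-1}\mu$,
$$
\|h_k*\mu\|_2\preceq\omega_k\|\phi_k*\mu\|_2\le\omega_k\|S_{k-1}\mu\|_2
\preceq\omega_kE_{k-1}^{1/2}.
$$
The last step uses the bounded overlap of the spectra of the $\Phi_j$. With
\eqref{res} and \eqref{FK}, this proves the first inequality. Consequently
$$
E_k\le(1+C\omega_k^2)E_{k-1}+C4^{-k\alpha}\|g\|_2^2,
$$
and $E_0\le\|\Phi_0\|_2^2$. Iteration gives the second inequality.
\end{proof}

\subsection{Proof of Theorem \ref{pos}(a)}
Existence is part of Theorem \ref{main}. We prove uniqueness in three steps.

(Step 1). Suppose that
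\begin{equation}\label{small}
\omega_k\le\delta(k+1)^{-1/2}\qquad\text{for all }k\ge0,
\end{equation}
where $\delta$ is a small constant. Let $\mu$ and $\mu'$ come from two solutions
with the same initial density $g\in L^2$. We show that $\nu:=\mu-\mu'$ vanishes.
By Lemma \ref{apriori}, $\|\Delta_k\nu\|_2\le C_g(k+1)^{-1/2+C\delta^2}$. So, for
small $\delta$,
$$
N:=\sup_{k\ge0}\,(k+1)^{1/4}\|\Delta_k\nu\|_2<\infty .
$$
By bounded overlap of the spectra,
\begin{equation}\label{Sl}
\|S_l\nu\|_2\preceq N\Big(\sum_{j\le l}(j+1)^{-1/2}\Big)^{1/2}
\preceq N(l+1)^{1/4}.
\end{equation}
Fix $k$, and define $k_i$ by $k_i+1=2^i(k+1)$. The function $K_k(\cdot,y)$ is
bounded and continuous, so \eqref{res} gives, pointwise,
$$
\Delta_k\nu=\lim_{l\to\infty}T_kS_l\nu
=T_kS_k\nu+\sum_{i\ge0}T_k(S_{k_{i+1}}-S_{k_i})\nu .
$$
The function $(S_{k_{i+1}}-S_{k_i})\nu$ has spectrum in $\{|\xi|\ge2^{k_i}\}$.
For $l\ge k$, \eqref{small} implies
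$\omega_l+2^{k-l}\omega_k\le2\delta(l+1)^{-1/2}$. Therefore Lemma \ref{ker} and
\eqref{Sl} give
$$
\|\Delta_k\nu\|_2\preceq\delta N\sum_{i\ge0}(k_i+1)^{-1/2}(k_{i+1}+1)^{1/4}
\preceq\delta N(k+1)^{-1/4}.
$$
Thus $N\le C\delta N$. For small $\delta$ this forces $N=0$.

(Step 2). Now assume the hypothesis of (a). The kernel $\kappa(rx,rz)$ has
modulus $\omega(r\,\cdot)$. For small $r$ and $i\le k$ we have
$\omega(r2^{i-k})\preceq\delta_0(k-i+1)^{-1/2}$. So the right side of
\eqref{omk}, for this modulus, is at most
$$
C\delta_0(k+1)^{-1/2}+2^{-k\alpha}\sum_{i\ge1}2^{-i\alpha}\omega(r2^i).
$$
The last sum tends to zero as $r\to0$. Hence, if $\delta_0$ is small enough,
\eqref{small} holds for all small $r$. By Step 1 and scaling, two solutions with
the same initial density $g\in L^2$ have the same measure
$\int_0^\infty\e^{-\lambda t}\bP(X_t\in\cdot)\dif t$ for all large $\lambda$. By
right continuity, they have the same one-dimensional distributions.

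(Step 3). Fix a Markov solution with semigroup $P_t$. Let $X$ be any solution,
with any initial law, and let $T$ be the time of its first jump of size greater
than $r$. By \eqref{LS},
$$
r^{-\alpha}\E T\asymp\bP(T<\infty)\le1,\qquad
\bP(X_T\in B)\le\kappa_1r^{-d-\alpha}|B|\,\E T
$$
for every Borel set $B$. So $X_{T+\cdot}$ is a solution with a bounded initial
density. By Step 2, $\E f(X_{T+t})=\E P_tf(X_T)$ for $f\in C_0(\R^d)$. As
$r\to0$, $T\to0$ in probability. Since $P_tf$ is continuous, we get
$\E f(X_t)=\E P_tf(X_0)$. Thus one-dimensional distributions are determined by
the initial law. This implies uniqueness in law, by
\cite[Theorem 4.4.2]{EK}.\qed

\subsection{Proof of Theorem \ref{pos}(b)}
Part (a) applies, because
$$
\omega(r)^2|\log r|\le2\int_r^{\sqrt r}\omega(s)^2s^{-1}\dif s\to0
\qquad(r\to0).
$$
By \eqref{omk} and Minkowski's inequality, $\sum_k\omega_k^2<\infty$. Start the
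Markov solution from a density $g\in L^2$. By Lemma \ref{apriori},
$\sup_kE_k<\infty$, so $\mu$ has a density in $L^2$. By \eqref{two}, $\mu$, $m$
and all $P_t(x,\cdot)$ have the same null sets.\qed

\subsection{Proof of Theorem \ref{pos}(c)}
Here constants may depend on $\omega$. Fix $y$, and put
$$
\varphi_t(x):=p^y_t(y-x),\qquad W(t,y):=\int\varphi_t\dif m .
$$
Write $r=t^{1/\alpha}$. By \eqref{levy} and \eqref{nu},
$W(t,y)\asymp r^{-d}V(y,r)$. Since $\partial_t\varphi_t=\sL_y\varphi_t$,
\eqref{adj} and Lemma \ref{bar} give
$$
|\partial_tW(t,y)|=\Big|\int(\sL_y-\sL)\varphi_t\dif m\Big|
\preceq\frac1t\int\omega(|x-y|)\rho_t(x-y)\,m(\mathrm dx).
$$
Split the integral into the ball $B(y,r)$ and dyadic annuli, and use Theorem
\ref{main}(i). This yields
\begin{equation}\label{logW}
|\partial_t\log W(t,y)|\preceq\frac1t\sum_{i\ge0}2^{-i\eps}\omega(2^it^{1/\alpha}).
\end{equation}
Since $\int_0^1\omega(2^ir)r^{-1}\dif r\preceq1+i$, the right side is integrable
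on $(0,1)$. Hence $\log W(t,\cdot)$ converges uniformly as $t\to0$. Each
$W(t,\cdot)$ is continuous, so the limit $w:=W(0+,\cdot)$ is continuous and
positive. Moreover
\begin{equation}\label{Vw}
V(y,r)\asymp r^dw(y),\qquad0<r\le1 .
\end{equation}
In particular $m$ has a locally bounded density. At each Lebesgue point of this
density, $W(t,y)$ converges to its value, by \eqref{levy}. So
$m(\mathrm dy)=w(y)\dif y$.

Put $p^\kappa(t,x,y):=p(t,x,y)w(y)$. The estimates follow from \eqref{Vw} and
Theorem \ref{main}. For $t\le1$, the kernels $P_t$, $t\partial_tP_t$ and
$t^2\partial_t^2P_t$ are dominated by convolution with $C\rho_t$. So the argument
of Subsection 4.2 gives analyticity on $L^p(\R^d)$.\qed

\subsection{Proof of Corollary \ref{sde}}
By It\^o's formula and a change of variables, the weak solutions form a Markov
solution for
$$
\kappa(x,z)=c_{d,\alpha}\,|\det A(x)|^{-1}
\big(|z|/|A(x)^{-1}z|\big)^{d+\alpha};
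$$
see \cite[(1.21)]{CZ16}. This kernel is even in $z$ and satisfies \eqref{H}. If
$A$ has modulus $\omega$, then $\kappa$ has modulus $C\omega$. Apply Theorems
\ref{main} and \ref{pos}(c).\qed

\section{Proof of Theorem \ref{neg}}

\subsection{Operators whose invariant measure is a Riesz product}
Let $N_k:=5^k$ and $c_k(x):=\cos(N_kx_1)$ for $k\ge1$. Fix a real even function
$\eta\in C_c^\infty(B(e_1,\frac12)\cup B(-e_1,\frac12))$ that equals $1$ on
$B(\pm e_1,\frac13)$. Put $\eta_k:=\eta(\cdot/N_k)$. Let $\psi$ be the Schwartz
function with Fourier transform $|\xi|^\alpha\eta(\xi)$. It is real and even, and
has integral zero. Let $c_{d,\alpha}|z|^{-d-\alpha}$ be the jump kernel of
$-(-\Delta)^{\alpha/2}$, and put
$\sigma(z):=|z|^{d+\alpha}\psi(z)/c_{d,\alpha}$. Then
$C_*:=\sup_z\sum_k|\sigma(N_kz)|$ is finite.

Given uniformly bounded Borel functions $b_k$, define
\begin{equation}\label{kap}
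\kappa(x,z):=\bar\kappa\Big(1+\sum_{k\ge1}b_k(x)\sigma(N_kz)\Big),\qquad
\bar\kappa:=\frac{\kappa_0+\kappa_1}2 .
\end{equation}
This kernel is even in $z$, and it satisfies \eqref{H} if
$\sup_k\|b_k\|_\infty$ is small enough. It is jointly continuous if the $b_k$ are
continuous and $\|b_k\|_\infty\to0$. Moreover,
\begin{equation}\label{mod}
|\kappa(x,z)-\kappa(y,z)|\le\bar\kappa C_*\sup_k|b_k(x)-b_k(y)|,
\end{equation}
and
\begin{equation}\label{symb}
\sL=-\frac{\bar\kappa}{c_{d,\alpha}}\Big(1-\sum_{k\ge1}b_k(x)\eta_k(D)\Big)
(-\Delta)^{\alpha/2}.
\end{equation}

Given numbers $a_k\in[0,\frac12]$, define the Riesz products
$$
R_k:=\lim_{J\to\infty}\prod_{k<j\le J}(1+a_jc_j(x))\dif x,\qquad k\ge0,
$$
as vague limits of measures on $\R^d$. The measure $R_k$ is
$2\pi/N_{k+1}$-periodic in $x_1$, is invariant under translations in the other
variables, and has mean one. For a $2\pi$-periodic function $g$ of $x_1$, let
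$\langle g\rangle_k$ be the mean of $gR_k$ over a period, and let
$\langle g\rangle$ be the Lebesgue mean of $g$. Expanding the product gives
\begin{equation}\label{mom}
\langle c_j\rangle_k=a_j/2,\qquad\langle c_ic_j\rangle_k=a_ia_j/4
\qquad(k<i<j).
\end{equation}
By Zygmund's theorem \cite[Chapter V, \S7]{Zy}, $R_0$ is singular with respect to
Lebesgue measure if $\sum a_k^2=\infty$.

\begin{lemma}\label{riesz}
Let $b_k=c_kg_k$, where $g_k$ is a continuous $2\pi/N_{k+1}$-periodic function of
$x_1$ with $\langle g_k\rangle_k=a_k$. Suppose that $g_k\equiv a_k$ for all $k$
larger than some $n$, and that \eqref{kap} satisfies \eqref{H}. Then the
invariant measure of every Markov solution is a multiple of $R_0$.
\end{lemma}

\begin{proof}
(Step 1). Put $v_k:=\eta_k(D)(b_km)$. Let $\widehat f\in
C_c^\infty(\R^d\setminus\{0\})$, and apply \eqref{adj} to
$(-\Delta)^{-\alpha/2}f$. By \eqref{symb}, $\widehat m=\sum_k\widehat v_k$ away
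from the origin, where the sum is locally finite. Hence
$$
m=Q+\sum_{k\ge1}v_k
$$
for a polynomial $Q$. Here and below, limits are taken against test functions
with Fourier transform in $C_c^\infty$. Let $\phi$ be as in the proof of Lemma
\ref{apriori}. Then $\phi*Q=\phi*m$ is a nonnegative polynomial of the same
degree as $Q$, and it is integrable against $\rho$. So its degree is less than
$\alpha<2$. A nonnegative affine function is constant, so $Q$ is constant.

Put $V_k:=Q+\sum_{j\le k}v_j$. This is a smooth function of polynomial growth,
with spectrum in $\{|\xi|\le\frac32N_k\}$. We claim that
\begin{equation}\label{rec}
v_k=a_k\eta_k(D)(c_kV_k)\quad\Longrightarrow\quad V_k=(1+a_kc_k)V_{k-1}.
\end{equation}
Indeed, the spectrum of $c_kv_k$ lies within $N_k/2$ of $\{0,\pm2N_ke_1\}$, so it
misses the support of $\eta_k$. The spectrum of $c_kV_{k-1}$ lies within
$\frac3{10}N_k$ of $\{\pm N_ke_1\}$, where $\eta_k=1$.

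(Step 2). Let $k>n$, so that $b_k=a_kc_k$. The spectrum of $m-V_k$ lies in
$\{|\xi|\ge\frac52N_k\}$, so $\eta_k(D)(c_k(m-V_k))=0$. Thus the hypothesis of
\eqref{rec} holds for every $k>n$. Multiplying the resulting identities gives
$m=V_nR_n$.

(Step 3). Suppose that $m=V_kR_k$ for some $k\ge1$. Then
$b_km=(c_kV_k)(g_kR_k)$. By periodicity and $\langle g_k\rangle_k=a_k$, the
spectrum of $g_kR_k-a_k$ lies in $\{|\xi|\ge5N_k\}$. The spectrum of $c_kV_k$
lies in $\{|\xi|\le\frac52N_k\}$. So $\eta_k(D)$ annihilates the product of these
two, and the hypothesis of \eqref{rec} holds again. Therefore
$m=V_{k-1}R_{k-1}$. By downward induction, $m=QR_0$.
\end{proof}

\subsection{Proof of (b) and (c)}
Take $g_k\equiv a_k:=c\,\omega(5^{-k})$ with a small constant $c>0$. Since
$\omega$ is nondecreasing and concave,
$$
|b_k(x)-b_k(y)|\le a_k\big(2\wedge N_k|x-y|\big)\le2c\,\omega(|x-y|).
$$
By \eqref{mod}, for small $c$ the kernel $\kappa$ satisfies \eqref{H} and has
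modulus $\omega$. By Lemma \ref{riesz}, we may take $m=R_0$ for every Markov
solution.

In case (b), $\sum a_k^2=\infty$. So $R_0$ is singular, and by \eqref{two} so is
every $P_t(x,\cdot)$.

In case (c), $\sum a_k=\infty$. Write $R_0=w_kR_k$ with
$w_k:=\prod_{j\le k}(1+a_jc_j)$, and put $r_k:=10/N_k$. We have
$|\nabla\log w_k|\le2N_k$, and $R_k(B(y,r_k))\asymp r_k^d$ by periodicity. Hence
$V(y,r_k)\asymp r_k^dw_k(y)$. Since every $N_j$ is odd,
$$
w_k(0)=\prod_{j\le k}(1+a_j)\to\infty,\qquad
w_k(\pi e_1)=\prod_{j\le k}(1-a_j)\to0 .
$$
As $p(t,x,\cdot)$ is continuous and positive, (c) follows.\qed

\subsection{Proof of (a)}
We choose $g_k$ so that it has mean $a_k$ under $R_k$ and mean zero under
Lebesgue measure. Let $k_0$ be large. Put $a_k:=20k^{-1/2}$ for $k\ge k_0$, and
$a_k:=0$, $g_k:=0$ for $k<k_0$. For $k\ge k_0$, define
$$
Z_k:=k^{-1/2}\sum_{k<j\le2k}c_j,\qquad H_k:=1\wedge(Z_k^2/25).
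$$
Since $\langle Z_k^2\rangle=\frac12$, we have $\langle H_k\rangle\le\frac1{50}$.
By \eqref{mom}, under $R_k$ the function $Z_k$ has mean at least $10/\sqrt2>7$
and variance at most $1$. So $\langle H_k\rangle_k\ge\frac34$ by Chebyshev's
inequality. Put
$$
g_k:=a_k\,\frac{H_k-\langle H_k\rangle}{\langle H_k\rangle_k-\langle H_k\rangle},
\qquad b_k:=c_kg_k .
$$
Then $g_k$ is $2\pi/N_{k+1}$-periodic, and
\begin{equation}\label{means}
\langle g_k\rangle=0,\qquad\langle g_k\rangle_k=a_k,\qquad|g_k|\le2a_k .
\end{equation}
For $k_0$ large, $a_k\le\frac12$ and the kernel \eqref{kap} satisfies \eqref{H}.

The Lipschitz constant of $b_k$ is $\preceq a_k25^k$. So, with $s=|x-y|$,
$$
|b_k(x)-b_k(y)|\preceq k^{-1/2}(1\wedge25^ks)\preceq(\log(\e+1/s))^{-1/2}.
$$
For the last step, note that $\log(\e+1/s)\preceq k$ if $s\ge625^{-k}$, and that
$25^ks\le s^{1/2}$ otherwise. By \eqref{mod}, $\kappa$ has the stated continuity.

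Define $\kappa^{(n,0)}$ by replacing $g_k$ with $0$ for $k>n$. Define
$\kappa^{(n,1)}$ by replacing $g_k$ with the constant $a_k$ for $k>n$. These
kernels are continuous and satisfy \eqref{H}, so they have Markov solutions. Both
sequences converge uniformly to $\kappa$. By \eqref{means}, Lemma \ref{riesz}
applies to $\kappa^{(n,0)}$ with the zero sequence in place of $(a_k)$, so its
invariant measure is Lebesgue measure. The lemma applies to $\kappa^{(n,1)}$ with
the sequence $(a_k)$, so its invariant measure is $R_0$.

The constants in \eqref{two} do not depend on $n$. Hence Lemma \ref{cpt} gives
two Markov solutions for $\kappa$. The first satisfies \eqref{two} with $m$ equal
to Lebesgue measure, which is \eqref{class} for all $t>0$. The second satisfies
\eqref{two} with $m=R_0$, which is singular because $\sum a_k^2=\infty$.\qed

\subsection{Proof of (d)}
Let $G:=\{x:\ n^{-1}\sum_{k\le n}c_k(x)\to0\}$. Its complement is Lebesgue null,
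by the strong law of large numbers for bounded orthogonal sequences. In
\eqref{kap} take $b_k:=a\,c_k\1_G$ with a small constant $a>0$. Suppose that $X$
solves the martingale problem, and put
$\mu:=\int_0^\infty\e^{-t}\,\bP(X_t\in\cdot)\dif t$.

Apply the identity $\int(F-\sL F)\dif\mu=\E F(X_0)$ to
$F=\e^{\mathrm i\lambda x_1}$. By \eqref{symb},
$$
\Big|\int\e^{\mathrm i\lambda x_1}\Big(1-\sum_jb_j(x)\eta_j(\lambda e_1)\Big)
\mu(\mathrm dx)\Big|\preceq|\lambda|^{-\alpha}.
$$
Take $\lambda=\pm N_k+l$ and $\lambda=\pm2N_k+l$, with a fixed integer $l$. As
$k\to\infty$, we get
$$
\int c_k(1-b_k)\,h\dif\mu\to0,\qquad\int\cos(2N_kx_1)\,h\dif\mu\to0
$$
for every trigonometric polynomial $h$ in $x_1$. The function $\1_G$ is a
$2\pi$-periodic Borel function of $x_1$. So by approximation in $L^1(\mu)$ the
same holds for $h=\1_G$. Since $2c_k^2=1+\cos(2N_kx_1)$, it follows that
$$
\int_Gc_k\dif\mu\to\frac a2\,\mu(G).
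$$
The averages over $k\le n$ of the left side tend to zero, by the definition of
$G$ and dominated convergence. Hence $\mu(G)=0$.

Thus $X$ spends no time in $G$. Since $\kappa=\bar\kappa$ off $G$, $X$ solves the
martingale problem for a multiple of $-(-\Delta)^{\alpha/2}$. So $X-X_0$ is a
rotationally symmetric stable process independent of $X_0$, and $\mu$ is
absolutely continuous. This gives $\mu(G)=1$, a contradiction.\qed

\end{document}
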